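\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}

\title{A Topological Lower Bound for Face Numbers\\ and its Application to Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}

\begin{abstract}
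We prove that closed smooth manifolds with small triangulations are
boundaries. If such a manifold has dimension $d$ and is not
null-cobordant, then every simplicial complex homotopy equivalent to it
has at least $\exp(d^{1/2-o(1)})$ vertices and at least
$d^{(1/4-o(1))d}$ faces of dimension $d$. The exponents $1/2$ and $1/4$
are both optimal. For real projective space we determine the least
number of facets in a triangulation up to an exponential factor: it lies
between $(cd)^{d/4}$ and $(Cd)^{d/4}$. Earlier lower bounds were
exponential.

The lower bounds come from a single inequality for the Hilbert function
of the face ring. It contains the recent $\exp(\Omega(\sqrt d))$ vertex
bounds of Frick, Hosseini, Myzelev, Narnapatti, and Vasileuski, and its
proof reduces the constant $2^{O(r^2)}$ in their Postnikov factorization
theorem to a polynomial in $r$. Other consequences concern tori,
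aspherical and symplectic manifolds, classical Lie groups, and
Pontryagin numbers. The method behind our construction also triangulates
the $d$-cube with at most $\pi^d\sqrt{d!}$ simplices.
\end{abstract}

\tableofcontents

\section{Introduction}

How small can a triangulated manifold be if it is not a boundary?
Write $f_i(K)$ for the number of $i$-dimensional faces of a simplicial
complex $K$. Brehm and K\"uhnel~\cite{BK} showed that a closed
combinatorial $d$-manifold other than the sphere has $f_0\geq 3d/2+3$.
The real and complex projective planes, which do not bound, attain this
value. In high dimensions the standard nonbounding example needs far
more: Frick, Hosseini, Myzelev, Narnapatti, and Vasileuski~\cite{FHMNV}
recently proved that the smallest triangulation of $\RP^d$ has
$\exp(\Theta(\sqrt d))$ vertices. Their lower bounds rely on topology
generated in bounded degrees, such as a long cup product of classes of
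degree one. We show that the cobordism class alone forces nearly the
same growth. Every triangulation $K$ of a closed smooth $d$-manifold
that is not a boundary satisfies
\[
 f_0(K)\geq\exp\bigl(d^{1/2-o(1)}\bigr).
\]

A second measure of size is the number of facets. Let $\mu(X)$ be the
least number of facets in a triangulation of $X$. The classical bounds
for projective space are
\[
 2^d\leq\mu(\RP^d)\leq\tfrac12(d+2)!,
\]
due to B\'ar\'any and Lov\'asz~\cite{BL} and to K\"uhnel~\cite{Kuhnel},
respectively. We prove that
\[
 (cd)^{d/4}\leq\mu(\RP^d)\leq(Cd)^{d/4},
\]
and that $\mu(M)\geq d^{(1/4-o(1))d}$ for every closed smooth
$d$-manifold $M$ that is not a boundary.

\paragraph{Notation.}
Simplicial complexes are finite, and $\log$ is the natural logarithm.
The letters $c$ and $C$ denote positive absolute constants that may
change between occurrences. An \emph{$r$-type} is a CW complex $T$ with
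$\pi_i(T)=0$ for all $i>r$, and $P_rX$ is the $r$th Postnikov section of
a space $X$. A closed smooth manifold \emph{bounds} if it is the boundary
of a compact smooth manifold; orientations play no role. Finally,
\[
 h_K(j)=\#\{\text{multisets of $j$ vertices whose underlying set is a face of }K\}
\]
is the Hilbert function of the face ring of $K$.

\medskip
All our lower bounds are derived from the following estimate.

\begin{theorem}[Main inequality]\label{thm:main}
Let $r\geq1$ and $d\geq2$ be integers, and put
\[
 m_r=\bigl\lceil48(r+2)^3\log_2(r+2)\bigr\rceil .
\]
Suppose that a simplicial complex $K$ has a map to an $r$-type that does
not factor, up to homotopy, through a CW complex of dimension less than
$d$. Then
\begin{equation}\label{eq:main}
 h_K(j)\geq\left(\frac{j}{m_r\sqrt d}\right)^{(d-1)/2}
 \qquad\text{for every }j\geq1.
\end{equation}
\end{theorem}

For $j$ of order $m_r\sqrt d$ this inequality counts vertices, and for
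$j=d$ it counts facets.

\begin{corollary}[Vertices and facets]\label{cor:faces}
Let $r\geq1$ and $d\geq2$. If some nonzero class in $H^d(K;A)$, for some
abelian group $A$, is pulled back from an $r$-type, then
\[
 f_0(K)\geq\exp\left(\frac{\sqrt d}{16m_r}\right)
 \qquad\text{and}\qquad
 f_d(K)\geq\left(\frac{d}{512m_r^2}\right)^{d/4}.
\]
\end{corollary}

\begin{remark}
The vertex bound, with $2^{O(r^2)}$ in place of $m_r$, is proved
in~\cite[Section~4]{FHMNV}. For cobordism we need $r$ of order $\log d$,
and in that range the earlier bound is vacuous.
\end{remark}

\paragraph{Idea of proof of Theorem~\ref{thm:main}.}
As in~\cite{FHMNV}, we view points of $|K|$ as probability distributions
on the vertices, and we enlarge $|K|$ to the set $Y$ of distributions for
which $m$ independent samples are likely to span a face. There are two
steps.

First, if \eqref{eq:main} fails, then the inclusion $|K|\subseteq Y$
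factors through dimension $d-1$. The entropy--Morse method
of~\cite{FHMNV} uses the entropy of a random vertex. We use instead the
entropy of a random point of $|K|$ with coordinates in $\frac1j\Z$, which
is at most $\log h_K(j)$. A new variable $t$ bounds the covariance of
this random point, and we subtract $\frac{d-1}2\log t$ from the entropy.
At a critical point, the vanishing of the $t$-derivative is the trace
bound needed to control the Hessian.

Second, maps from $|K|$ to $r$-types extend over $Y$ once $m\geq m_r$.
This requires contracting small subcomplexes of $K$. The cone from a
random vertex covers most of such a subcomplex, and what remains has at
most half the size in a suitable weighted count. Repeating this costs
only a polynomial in $r$.

\subsection{Manifolds that do not bound}

Every mod-two cohomology class of $BO$ of degree $d$ is pulled back from
a Postnikov section of height $O(\log d)$; see Lemma~\ref{lem:bott}.
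Together with Thom's theorem, this gives our principal application.

\begin{theorem}[Nonbounding manifolds]\label{thm:cobordism}
Let $M$ be a closed smooth manifold of dimension $d\geq2$ that does not
bound. Every simplicial complex $K$ homotopy equivalent to $M$ satisfies
\begin{equation}\label{eq:cobordism}
 f_0(K)\geq\exp\left(\frac{c\sqrt d}{\log^4d}\right)
 \qquad\text{and}\qquad
 f_d(K)\geq\left(\frac{cd}{\log^8d}\right)^{d/4}.
\end{equation}
Conversely, for every $d\geq4$ some closed smooth $d$-manifold that does
not bound has a triangulation with $\exp(O(\sqrt d\log d))$ vertices and
at most $(Cd)^{d/4}$ facets.
\end{theorem}

In particular, \eqref{eq:cobordism} holds for every closed smooth
manifold of odd Euler characteristic. There is no assumption on the
fundamental group or on the connectivity of $M$.

\subsection{Facets of real projective spaces}

For $\RP^d$ one may take $r=1$, and the logarithms disappear. The
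matching construction starts from the block structure used by
Adiprasito, Avvakumov, and Karasev~\cite{AAK}, and triangulates its cells
at random.

\begin{theorem}[Projective-space triangulations]\label{thm:rp}
Let $d\geq2$. Every simplicial complex homotopy equivalent to $\RP^d$ has
at least $(cd)^{d/4}$ faces of dimension $d$. There is a triangulation of
$\RP^d$ with at most $(Cd)^{d/4}$ facets and $\exp(O(\sqrt d\log d))$
vertices.
\end{theorem}

\subsection{Other applications}

\paragraph{Postnikov factorization.}
The factorization theorem of~\cite{FHMNV} holds with a polynomial
constant.

\begin{corollary}[Polynomial Postnikov factorization]\label{cor:postnikov}
Let $K$ have $N\geq2$ vertices, and let $r\geq1$. There is a map from
$|K|$ to a finite CW complex of dimension at most $256m_r^2\log^2N$
through which every map from $|K|$ to an $r$-type factors up to homotopy.
\end{corollary}

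\paragraph{Further classes of manifolds.}
The first part of the next corollary gives superexponential facet bounds
for several classical families. The second improves the bound
$\exp(\Omega(\sqrt n))$ obtained in~\cite{FHMNV} for the orthogonal and
unitary groups.

\begin{corollary}[Geometric consequences]\label{cor:geometric}
Let $K$ be homotopy equivalent to a closed connected manifold $M$ of
dimension $d\geq2$.
\begin{enumerate}
\item If $M$ is aspherical (for example, a torus), symplectic (for
example, a complex projective space), or a quaternionic projective space,
then $f_d(K)\geq(cd)^{d/4}$.
\item If $M$ is $\mathrm{SO}(n)$, $\mathrm U(n)$, $\mathrm{SU}(n)$, or
$\mathrm{Sp}(n)$, then \eqref{eq:cobordism} holds. In particular,
$f_0(K)\geq\exp(n^{1-o(1)})$.
\item If $M$ is smooth and oriented, then all its Pontryagin numbers are
divisible by every prime $\ell$ with
$(\ell\log d)^4\log f_0(K)\leq c\sqrt d$.
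\end{enumerate}
\end{corollary}

\paragraph{Triangulations of the cube.}
Our estimate for random triangulations applies to any polytope.

\begin{corollary}[The cube]\label{cor:cube}
The cube $[0,1]^d$ has a triangulation without new vertices that has at
most $\pi^d\sqrt{d!}$ simplices of dimension $d$.
\end{corollary}

By Hadamard's determinant inequality, at least $2^dd!/(d+1)^{(d+1)/2}$
simplices are needed, so this is optimal up to an exponential factor. The
best earlier upper bound that we know of is $O(0.816^d\,d!)$, due to
Orden and Santos~\cite{OS}.

\subsection{Historical context}

\paragraph{Small triangulations.}
The first triangulations of $\RP^d$ with subexponentially many vertices
were found in~\cite{AAK}. Superpolynomial vertex lower bounds, and a
construction with $\exp(O(\sqrt d))$ vertices, are due to~\cite{FHMNV},
where the older literature is surveyed. For recent work in small
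dimensions, see~\cite{GSY,LLN}. We know of no earlier superpolynomial
vertex bound that applies to all nonbounding smooth manifolds.

For facets, Avvakumov and Karasev~\cite{AK} extended the bound $2^d$
of~\cite{BL} to a wider class of spaces and cell structures. To our
knowledge, no superexponential lower bound was known for $\RP^d$.

\paragraph{Sources of the methods.}
The use of entropy as a Morse function, the sampling energy, and the
estimate for its Hessian are taken from~\cite{FHMNV}. Zhang~\cite{Zhang}
has adapted their critical-point method to list replicability. Our
covariance constraint was suggested by the control of covariance in
Eldan's stochastic localization~\cite{Eldan}. Coning from a random vertex
is a standard device in the study of coboundary
expansion~\cite{MW,Gromov}.

Stong's computation~\cite{Stong} shows that Stiefel--Whitney classes
vanish on the $r$-connected cover of $BO$ up to a degree exponential in
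$r$. Kuhn~\cite{Kuhn} proved a general form of the principle that each
step of Adams filtration doubles a connectivity.
Lemma~\ref{lem:doubling} is a version of this principle for Postnikov
sections. Lemma~\ref{lem:random} is a piecewise linear relative of the
Kac--Rice computations of Edelman and Kostlan~\cite{EK}.

\paragraph{Organization of the paper.}
Theorem~\ref{thm:main} and Corollaries~\ref{cor:faces}
and~\ref{cor:postnikov} are proved in Section~\ref{sec:main}.
Section~\ref{sec:rp} treats projective spaces and the cube.
Section~\ref{sec:cobordism} deals with characteristic classes and
contains the proofs of Theorem~\ref{thm:cobordism} and
Corollary~\ref{cor:geometric}.

\section{The main inequality}\label{sec:main}

In this section $K$ has vertex set $V$, with $N=|V|\geq1$. We realize
$|K|$ in the simplex $\Delta\subseteq\R^V$ of probability distributions
on $V$. For an integer $m\geq2$ and $p\in\Delta$, let
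\[
 E(p)=\Pr\bigl[\{v_1,\ldots,v_m\}\notin K\bigr],
 \qquad
 Y_m=\{p\in\Delta:E(p)\leq1/2\},
\]
where $v_1,v_2,\ldots$ are independent samples from $p$. The function $E$
is a polynomial that vanishes on $|K|$. For symmetric matrices,
$A\preceq B$ means that $B-A$ is positive semidefinite.

\subsection{Preliminary lemmas}

The first lemma is a standard consequence of Morse theory~\cite{Milnor}:
one perturbs $\mathcal F$ to a Morse function on a regular superlevel
set. A detailed proof is in~\cite[Section~2.1]{FHMNV}.

\begin{lemma}[Superlevel sets]\label{lem:morse}
Let $\mathcal F$ be a smooth function on a manifold without boundary, and
let $b_0<b_1$. Suppose that $\{\mathcal F\geq b_0\}$ is compact, and that
at no critical point is the Hessian of $\mathcal F$ nonnegative on a
subspace of dimension $d$. Then some set $W$ with
$\{\mathcal F\geq b_1\}\subseteq W\subseteq\{\mathcal F\geq b_0\}$ has
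the homotopy type of a finite CW complex of dimension at most $d-1$.
\end{lemma}

The second lemma is from~\cite[Section~4.3]{FHMNV}. We recall its short
proof.

\begin{lemma}[Hessian of the energy]\label{lem:energy}
For each $p\in\Delta$, the Hessian of $E$ at $p$, on vectors with
coordinate sum zero, is represented by a symmetric matrix $S$ with
\[
 |S_{uv}|\leq2m^2
 \qquad\text{and}\qquad
 \sum_{u,v\in V}p_up_vS_{uv}^2\leq m^2/2 .
\]
\end{lemma}

\begin{proof}
Let $I$ be the indicator of the event defining $E$. Put
$g(u,v)=\E[I\mid v_1=u,v_2=v]$ and $g(u)=\E[I\mid v_1=u]$. The Hessian is
$m(m-1)g(u,v)$. On vectors with sum zero we may replace $g(u,v)$ by
$\tilde g(u,v)=g(u,v)-g(u)-g(v)+\E I$, which lies in $[-2,2]$. The
variables $\tilde g(v_i,v_l)$ with $i<l$ are the second-order terms in
the orthogonal Hoeffding decomposition of $I$. Hence
$\binom m2\E\,\tilde g(v_1,v_2)^2\leq\operatorname{Var}I\leq1/4$. Take
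$S=m(m-1)\tilde g$.
\end{proof}

\subsection{The entropy bound}

\begin{theorem}[Entropy bound]\label{thm:entropy}
Let $m,d\geq2$ and $j\geq1$ be integers with
\[
 h_K(j)<\left(\frac{j}{m\sqrt d}\right)^{(d-1)/2}.
\]
Then the inclusion $|K|\to Y_m$ factors, up to homotopy, through a finite
CW complex of dimension at most $d-1$.
\end{theorem}

\begin{proof}
Set
\[
 h=h_K(j),\qquad a=\frac{d-1}2,\qquad \kappa=\frac{m\sqrt d}2,\qquad
 t_1=\frac1{2\kappa},\qquad \delta=\frac1{24Nm^2}.
\]
The hypothesis says that $h<(jt_1)^a$. In particular, $1/j<t_1<1$.

\paragraph{The domain.}
Let $\mathcal X$ be the set of points of $|K|$ with all coordinates in
$\frac1j\Z$. It has $h$ elements. For a probability distribution $\nu$ on
$\mathcal X$, let $X\in\R^V$ be a random vector with law $\nu$. For
$t>0$, define
\[
 p=\E X,\qquad A=\E XX^{\mathsf T}-pp^{\mathsf T},\qquad
 D=\diag(p)+\delta I,\qquad G=tD-A .
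\]
Let $\Omega$ be the set of pairs $(\nu,t)$ such that
\[
 \nu\text{ has full support},\qquad \frac1{2j}<t<1,\qquad
 G\text{ is positive definite},\qquad E(p)<\kappa t .
\]
It is a bounded open subset of an affine space.

For $x\in|K|$, let $\nu^x$ be the law of the empirical distribution of
$j$ independent samples from $x$. This is a distribution on $\mathcal X$
that depends continuously on $x$. It has $p=x$ and
$A=(\diag(x)-xx^{\mathsf T})/j$. At $(\nu^x,1/j)$ we therefore have
$G\succeq(\delta/j)I$ and $E(p)=0$. Let $\bar\nu$ be the uniform
distribution on $\mathcal X$. By compactness, for small $s>0$ the formula
\[
 \iota(x)=\bigl((1-s)\nu^x+s\bar\nu,\ 1/j\bigr)
\]
defines a map $\iota\colon|K|\to\Omega$, and letting $s$ decrease to zero
gives a homotopy in $Y_m$ from $p\circ\iota$ to the inclusion. Fix such
an $s$.

\paragraph{The function.}
On $\Omega$ consider the barrier
\[
 \beta(\nu,t)=\log\det G+\log\bigl(\kappa t-E(p)\bigr)
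 +\log\Bigl(t-\frac1{2j}\Bigr)+\sum_{x\in\mathcal X}\log\nu(x).
\]
Each of its terms is bounded above. Choose $b>0$ so that $\beta\leq b$ on
$\Omega$ and $\beta\geq-b$ on the compact set $\iota(|K|)$. Then choose
$\varepsilon>0$ with $\log h+3\varepsilon b<a\log(jt_1)$, and put
\[
 \mathcal F(\nu,t)=H(\nu)-a\log(jt)+\varepsilon\beta(\nu,t),
 \qquad H(\nu)=-\sum_{x\in\mathcal X}\nu(x)\log\nu(x).
\]
Since $H\geq0$, we have $\mathcal F\geq-\varepsilon b$ on $\iota(|K|)$.

On the set $U=\{\mathcal F\geq-2\varepsilon b\}$, the bound $H\leq\log h$
gives $a\log(jt)\leq\log h+3\varepsilon b$. Hence $t<t_1$ and
$E(p)<\kappa t_1=1/2$, so $p$ maps $U$ into $Y_m$. Moreover,
$H-a\log(jt)$ is bounded above on $\Omega$. Thus $\beta$, and with it
each term of $\beta$, is bounded below on $U$. Together with $t<t_1<1$,
this shows that $U$ is compact.

\paragraph{The Hessian at a critical point.}
Let $(\nu,t)$ be a critical point of $\mathcal F$, and abbreviate
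$\theta=\kappa t-E(p)>0$. The equation $\partial_t\mathcal F=0$ reads
\[
 \frac at=\varepsilon\left(\tr(G^{-1}D)+\frac\kappa\theta
 +\frac1{t-1/(2j)}\right),
\]
and hence
\begin{equation}\label{eq:critical}
 2\varepsilon t\left(\tr(G^{-1}D)+\frac\kappa\theta\right)<2a=d-1 .
\end{equation}

A tangent vector that fixes $t$ has the form $\dot\nu=\varphi\nu$, where
$\varphi\in L^2(\nu)$ has mean zero. Along the line in this direction,
$p$ has constant velocity $z=\E[\varphi(X)(X-p)]$, whose coordinates sum
to zero. The only term of $G$ that is not affine in $\nu$ is
$pp^{\mathsf T}$, so $\ddot G=2zz^{\mathsf T}$. With $S$ as in
Lemma~\ref{lem:energy}, the second derivatives along the line satisfy
\[
 H''=-\|\varphi\|^2,\qquad
 (\log\det G)''\leq2z^{\mathsf T}G^{-1}z,\qquad
 \bigl(\log(\kappa t-E)\bigr)''\leq-\frac{z^{\mathsf T}Sz}{\theta}.
\]
The two inequalities use the concavity of $\log\det$ and of $\log$. The
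other terms of $\mathcal F$ are concave along the line. Therefore
\begin{equation}\label{eq:second}
 \mathcal F''\leq-\|\varphi\|^2+2\varepsilon z^{\mathsf T}G^{-1}z
 +\frac\varepsilon\theta\,|z^{\mathsf T}Sz| .
\end{equation}

Suppose that the Hessian is nonnegative on a subspace of dimension $d$.
This subspace contains $d-1$ vectors that fix $t$ and correspond to
orthonormal functions $\varphi_1,\ldots,\varphi_{d-1}$. Let $z_i$ be
their velocities, and put $A'=\sum_iz_iz_i^{\mathsf T}$. Bessel's
inequality, applied to the functions $\langle y,X-p\rangle$ for
$y\in\R^V$, gives $A'\preceq A$. Hence $A'\preceq tD$, and
\[
 \sum_iz_i^{\mathsf T}G^{-1}z_i=\tr(G^{-1}A')\leq t\tr(G^{-1}D).
\]
Since $SA'S$ and $SDS$ are positive semidefinite, we also have
\[
 \sum_i(z_i^{\mathsf T}Sz_i)^2\leq\tr(A'SA'S)\leq t^2\tr(DSDS)
 =t^2\sum_{u,v}(p_u+\delta)(p_v+\delta)S_{uv}^2 .
\]
By Lemma~\ref{lem:energy}, the last sum is at most
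$m^2/2+4m^4\bigl((1+N\delta)^2-1\bigr)\leq m^2$. The Cauchy--Schwarz
inequality now gives
$\sum_i|z_i^{\mathsf T}Sz_i|\leq tm\sqrt d=2t\kappa$. Summing
\eqref{eq:second} over $i$, we obtain
\[
 0\leq-(d-1)+2\varepsilon t\left(\tr(G^{-1}D)+\frac\kappa\theta\right),
\]
which contradicts \eqref{eq:critical}.

\paragraph{Conclusion.}
Lemma~\ref{lem:morse}, with levels $-2\varepsilon b$ and
$-\varepsilon b$, gives a set $W$ with $\iota(|K|)\subseteq W\subseteq U$
that is homotopy equivalent to a finite CW complex of dimension at most
$d-1$. The composite $|K|\xrightarrow{\iota}W\xrightarrow{p}Y_m$ is
homotopic to the inclusion.
\end{proof}

\subsection{Extension with polynomially many samples}

In this subsection every complex contains the empty face. Fix an integer
$w\geq3$, and define the \emph{weight} of a complex $L$ by
\[
 \|L\|=\sum_{\eta\in L}w^{|\eta|}.
\]
If $|\eta|\leq w$, the full simplex on $\eta$ has weight
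$(1+w)^{|\eta|}\leq ew^{|\eta|}$. Thus passing from a set of such faces
to the complex they generate costs at most a factor $e$. For a vertex
$v$, write $v*L=L\cup\{\eta\cup\{v\}:\eta\in L\}$. Its weight is at most
$(1+w)\|L\|$.

\begin{lemma}[Repeated coning]\label{lem:coning}
Let $p\in\Delta$, and let $F\colon2^V\to\R$ be a function that is
nondecreasing under inclusion and satisfies
\[
 \E_{v\sim p}F(\eta\cup\{v\})\leq F(\eta)+1
 \qquad\text{for all }\eta\subseteq V.
\]
Let $L\subseteq2^{\supp p}$ be a complex of dimension less than $w$ on
which $F\leq\lambda$. Then there is a complex $\widehat L$ with at least
one vertex such that $L\subseteq\widehat L\subseteq2^{\supp p}$, the
inclusion $|L|\to|\widehat L|$ is null-homotopic, and
\[
 \dim\widehat L\leq\dim L+1,\qquad
 \|\widehat L\|\leq3w\|L\|,\qquad
 F\leq\lambda+8w(1+\log_2\|L\|)\ \text{ on }\widehat L .
\]
\end{lemma}

\begin{proof}
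We describe one round. Given $v\in V$, call a face $\eta\in L$
\emph{good} if $F(\eta\cup\{v\})\leq\lambda+8w$, and \emph{bad}
otherwise. By Markov's inequality, each face is bad with probability at
most $1/(8w)$ when $v\sim p$. Choose $v\in\supp p$ for which
$\sum_{\eta\text{ bad}}w^{|\eta|}\leq\|L\|/(8w)$. Some face is then good,
and the good faces form a subcomplex $L^+$. On $L\cup(v*L^+)$ we have
$F\leq\lambda+8w$.

If no face is bad, then $L$ contracts inside $v*L$, and we stop.
Otherwise let $L^-$ be the complex generated by the bad faces, and put
\[
 L'=L^-\cup\bigl(v*(L^-\cap L^+)\bigr).
\]
The inclusion of $L$ in $L\cup(v*L^+)$ is homotopic to a map into $L'$.
To see this, first replace $v$ by a new vertex $v'$. The cone $v'*L^+$
strongly deformation retracts onto the cone $v'*(L^-\cap L^+)$, which
contains its intersection with $L^-$. Extend the deformation by the
identity on $L^-$, and compose with the simplicial map that sends $v'$ to
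$v$.

Every face of $L^-\cap L^+$ is a proper subset of a bad face, so
$\dim L'\leq\dim L$. Furthermore,
\[
 \|L'\|\leq(1+w)\|L^-\|\leq\frac{e(1+w)}{8w}\|L\|\leq\frac12\|L\| .
\]

Repeat with $L'$ and $\lambda+8w$. Every complex has weight at least one,
so the process stops after at most $1+\log_2\|L\|$ rounds. Let
$\widehat L$ be the union of the complexes $L\cup(v*L^+)$ from all
rounds. Its weight is at most $2(1+w)\|L\|\leq3w\|L\|$, and the
homotopies concatenate to a contraction of $L$ in $\widehat L$.
\end{proof}

\begin{theorem}[Extension theorem]\label{thm:extension}
Let $r\geq1$ and $m\geq m_r$. Every map $g\colon|K|\to T$ to an $r$-type
is homotopic to the restriction of a map $Y_m\to T$.
\end{theorem}

\begin{proof}
Take $w=r+2$. For $p\in\Delta$ and $\eta\subseteq V$, define
\[
 F_p(\eta)=\sum_{i=0}^{m-1}\Pr\bigl[\eta\cup\{v_1,\ldots,v_i\}\notin K\bigr].
\]
This is nondecreasing in $\eta$ and continuous in $p$. The difference
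$\E_{v\sim p}F_p(\eta\cup\{v\})-F_p(\eta)$ telescopes to a difference of
two probabilities, so it is at most one. Also,
\begin{equation}\label{eq:levels}
 F_p(\eta)=m\ \text{ if }\eta\notin K,
 \qquad
 F_p(\varnothing)\leq m/2\ \text{ if }p\in Y_m .
\end{equation}

Subdivide $\Delta$ so finely that $|F_p(\eta)-F_{p'}(\eta)|\leq1$ for all
$\eta$ whenever $p$ and $p'$ lie in a common simplex. Let $Y'$ be the
subcomplex generated by the simplices that meet $Y_m$. It contains the
induced subdivision $K'$ of $K$, and $F_p(\varnothing)\leq m/2+1$ on
$|Y'|$.

\paragraph{Carriers.}
Put $\Lambda=24w^2\log_2w-1$. To each simplex $\tau$ of $Y'$ of dimension
$i$, where $0\leq i\leq r+1$, we assign a complex $C_\tau\subseteq2^V$
with at least one vertex and with the following properties.
\begin{enumerate}
\item $\dim C_\tau\leq i$ and $\|C_\tau\|\leq w^{3i+3}$.
\item $F_p\leq m/2+1+(i+1)\Lambda$ on $C_\tau$, for every $p\in\tau$.
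\item $|C_\tau|$ lies in the smallest face of $\Delta$ that contains
$\tau$.
\item $C_\tau$ contains the union $L_\tau$ of the complexes assigned to
the proper faces of $\tau$, and this inclusion is null-homotopic.
\end{enumerate}
For a vertex $\tau$, we set $L_\tau=\{\varnothing\}$.

Proceed by induction on $i$, and let $p$ be the barycenter of $\tau$. The
complex $L_\tau$ has dimension at most $i-1$, and its vertices lie in
$\supp p$. Since $i+1\leq w$, its weight is at most
$w^{3i+1}\leq w^{3w-2}$. Moreover, $F_p\leq m/2+2+i\Lambda$ on $L_\tau$.
Let $C_\tau$ be the complex given by Lemma~\ref{lem:coning} for $L_\tau$
and $F_p$. Properties 1, 3, and 4 follow at once. Moving from $p$ to
another point of $\tau$ changes $F_p$ by at most one, so property 2
follows from
\[
 2+8w\bigl(1+(3w-2)\log_2w\bigr)\leq\Lambda .
\]

\paragraph{The extension.}
Since $m\geq48w^3\log_2w$, we have $m/2+1+w\Lambda<m$. By
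\eqref{eq:levels}, every $C_\tau$ is a subcomplex of $K$. Using property
4, construct simplex by simplex a map $\rho$ from the $(r+1)$-skeleton of
$Y'$ to $|K|$ with $\rho(\tau)\subseteq|C_\tau|$. Because $\pi_i(T)=0$
for $i>r$, the composite $g\rho$ extends to a map
$\bar g\colon|Y'|\to T$.

For a simplex $\tau$ in the $(r+1)$-skeleton of $K'$, property 3 shows
that $\tau$ and $\rho(\tau)$ lie in a common simplex of $K$. On this
skeleton, the straight-line homotopy therefore joins $\rho$ to the
inclusion, and so $\bar g$ is homotopic to $g$ there. This homotopy
extends over the remaining simplices of $K'$, again because the higher
homotopy groups of $T$ vanish. Restrict $\bar g$ to $Y_m$.
\end{proof}

\subsection{Proof of the main inequality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=m_r$. By Theorem~\ref{thm:extension}, the given map factors up to
homotopy through the inclusion $|K|\to Y_m$. If \eqref{eq:main} failed
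for some $j$, Theorem~\ref{thm:entropy} would factor it through a complex
of dimension at most $d-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faces}]
Write $m=m_r$. A map that is nonzero on $H^d$ cannot factor through a
complex of smaller dimension, so Theorem~\ref{thm:main} applies. For
$j=\lfloor8m\sqrt d\rfloor\geq e^2m\sqrt d$ it gives
$N^j\geq h_K(j)\geq e^{d-1}\geq e^{d/2}$, which is the vertex bound.

Let $K_0$ be the subcomplex generated by the $d$-faces of $K$. The pair
$(K,K_0)$ has no relative $d$-cells, so $H^d(K;A)\to H^d(K_0;A)$ is
injective. Hence Theorem~\ref{thm:main} applies to $K_0$ as well. A
$d$-simplex supports $\binom{2d}d\leq4^d$ multisets of size $d$. Taking
$j=d$, we get
\[
 4^df_d(K)\geq h_{K_0}(d)\geq\left(\frac d{m^2}\right)^{(d-1)/4}
 \geq\left(\frac d{2m^2}\right)^{d/4},
\]
where the last step uses $d/m^2\leq2^d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:postnikov}]
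Let $m=m_r$, let $d$ be the least integer greater than $256m^2\log^2N$,
and let $j=\lfloor8m\sqrt d\rfloor$. Then $j\geq e^2m\sqrt d$ and
$h_K(j)\leq N^j<e^{d/2}\leq e^{d-1}$. Apply
Theorems~\ref{thm:entropy} and~\ref{thm:extension}.
\end{proof}

\section{Facets of projective space triangulations}\label{sec:rp}

\subsection{The lower bound}

The space $\RP^\infty$ is a $1$-type, and the inclusion
$\RP^d\to\RP^\infty$ is nonzero on $H^d(-;\F_2)$. The first assertion of
Theorem~\ref{thm:rp} is therefore the case $r=1$ of
Corollary~\ref{cor:faces}.

\subsection{A matching construction}

\paragraph{Random triangulations of a polytope.}
Let $P$ be a polytope of dimension $q$, and identify its affine hull with
$\R^q$. For $\xi\in\R^q$, let $p_\xi$ be the probability distribution on
the vertices of $P$ with $p_\xi(v)$ proportional to
$e^{\langle\xi,v\rangle}$. Define
\[
 \omega(P)=\int_{\R^q}\sqrt{\det\Cov(p_\xi)}\,d\xi ,
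\]
with $\omega=1$ for a point. This is the Riemannian volume of the family
$\{p_\xi\}$ in the Fisher metric $\sum_vdp(v)^2/p(v)$. In particular, it
is an affine invariant of $P$.

Give the vertices of $P$ independent random heights with the Gumbel
distribution function $s\mapsto\exp(-e^{-s})$. The upper faces of the
convex hull of the lifted vertices project to a subdivision of $P$, which
is almost surely a triangulation. We call it the \emph{random
triangulation} of $P$. Its restriction to a face is the random
triangulation of that face.

\begin{lemma}[Random triangulations]\label{lem:random}
The expected number of $q$-simplices in the random triangulation of $P$
is at most $\sqrt{q!}\,\omega(P)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a set of $q+1$ affinely independent vertices, and let
$\det\sigma$ be the determinant of the vectors $(1,v)$ with $v\in\sigma$.
Let $\alpha(v)=s-\langle\xi,v\rangle$ be the affine function that agrees
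with the heights on $\sigma$. The simplex $\sigma$ occurs exactly when
all other heights lie below $\alpha$. Changing variables from the heights
on $\sigma$ to $(s,\xi)$, we find that it occurs with probability
\[
 |\det\sigma|\iint\prod_{v\in\sigma}e^{-\alpha(v)}
 \exp\Bigl(-\sum_{v}e^{-\alpha(v)}\Bigr)\,ds\,d\xi
 =q!\,|\det\sigma|\int\prod_{v\in\sigma}p_\xi(v)\,d\xi .
\]
Here the sum runs over all vertices, and the integral over $s$ is a Gamma
integral. Summing over $\sigma$, the expected number of $q$-simplices is
\[
 \frac1{q+1}\int\E\bigl|\det\bigl((1,v_0),\ldots,(1,v_q)\bigr)\bigr|\,d\xi ,
\]
where $v_0,\ldots,v_q$ are independent with law $p_\xi$. By the
Cauchy--Binet formula, this determinant has second moment
$(q+1)!\det\Cov(p_\xi)$. The Cauchy--Schwarz inequality finishes the
proof.
\end{proof}

\begin{lemma}[Products and joins]\label{lem:volume}
We have $\omega(P\times P')=\omega(P)\omega(P')$. If $J$ is a join of
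polytopes $P_u$ of dimensions $b_u$, and $b=\dim J$, then
\[
 \Gamma\Bigl(\frac{b+1}2\Bigr)\omega(J)
 =\prod_u\Gamma\Bigl(\frac{b_u+1}2\Bigr)\omega(P_u).
\]
In particular, an $a$-simplex has
$\omega=\pi^{(a+1)/2}/\Gamma(\frac{a+1}2)$, and a $b$-cube has
$\omega=\pi^b$.
\end{lemma}

\begin{proof}
For a product, each $p_\xi$ is a product measure, and the integral
factors. An affine function on a join is an arbitrary tuple of affine
functions on its factors. The family of $J$ therefore consists of all
mixtures $\sum_ut_up^{(u)}$, where $t$ is a positive probability vector
and $p^{(u)}$ belongs to the family of $P_u$. If $g_u$ is the Fisher
metric of the latter family, then that of $J$ is
$\sum_udt_u^2/t_u+\sum_ut_ug_u$. Hence
\[
 \omega(J)=\prod_u\omega(P_u)\cdot\int\prod_ut_u^{(b_u-1)/2}\,dt .
\]
Since $b+1=\sum_u(b_u+1)$, the Dirichlet integral gives the formula. A
simplex is a join of points, and a cube is a product of segments.
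\end{proof}

These two lemmas prove Corollary~\ref{cor:cube}.

\paragraph{A subdivision of the simplex.}
Let $n=d+1$ and $k=\lceil\sqrt n\rceil$. Partition $[n]$ into at most $k$
blocks $R_u$, each of size at most $k$. In $\R^n=\prod_u\R^{R_u}$, define
\[
 P=\prod_u\conv\{0,e_i:i\in R_u\},\qquad
 P'=\conv\bigcup_u[0,1]^{R_u},\qquad Q=P+P' .
\]
Each of these polytopes contains, with a point $z$, every $z'$ such that
$0\leq z'\leq z$. The cone of $Q$ at the origin is the nonnegative
orthant. Call a face of $Q$ \emph{outer} if it does not contain the
origin. Under radial projection, the outer faces subdivide the standard
simplex on $[n]$. For $S\subseteq[n]$, the face $Q_S=Q\cap\R^S$ arises
from the same construction with blocks $R_u\cap S$, and its outer faces
subdivide the simplex on $S$.

\begin{lemma}[Outer faces]\label{lem:outer}
Any two points in a common outer face of $Q$ have intersecting supports.
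For nonempty $S$, the polytope $Q_S$ has at most $6^n$ outer facets. Each
is affinely isomorphic to a product of at most $k$ simplices and one
further factor, which is a join of cubes of dimension at most $k$.
\end{lemma}

\begin{proof}
Every outer face lies in an outer facet. We treat the outer facets of
$Q$; the argument for $Q_S$ is the same. Such a facet maximizes a linear
functional $y\neq0$. All $y_i$ are nonnegative, since $y_i<0$ would place
the facet in the hyperplane $z_i=0$. The facet equals $F+F'$, where $F$
and $F'$ are the faces of $P$ and $P'$ that maximize $y$.

Put $T_u=R_u\cap\supp y$, and let $S_u\subseteq T_u$ be the set of
indices in $T_u$ where $y$ is largest. Let $U$ be the set of blocks $u$
that maximize $\sum_{i\in R_u}y_i$. For $u\in U$, the set $T_u$ is
nonempty. Then $F=\prod_uF_u$, where $F_u=\conv\{e_i:i\in S_u\}$ if
$T_u\neq\varnothing$, and $F_u$ is the whole factor of $P$ otherwise.
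Also,
\[
 F'=\conv\bigcup_{u\in U}\bigl(\mathbf1_{T_u}+[0,1]^{R_u\setminus T_u}\bigr),
\]
which is a join of cubes.

Every point of $F'$ is positive on all of $T_u$ for some $u\in U$, and
every point of $F$ is positive somewhere on that $T_u$. This proves the
claim about supports. The data $(S_u)$, $(T_u)$, and $U$ determine the
facet, and they can be chosen in at most $3^n2^k\leq6^n$ ways.

Finally, a vector parallel to $F'$ vanishes outside the blocks in $U$ and
is constant on $T_u$ for each $u\in U$. On each of these blocks, a vector
parallel to $F$ is supported in $T_u$ and has sum zero. Only the zero
vector does both, so $F+F'$ is affinely isomorphic to $F\times F'$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:rp}]
Let $\mathcal T$ be the restriction of the random triangulation of $Q$ to
the outer faces. For $S\subseteq[n]$, the simplices of $\mathcal T$ that
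lie in $\R^S$ form a complex $\mathcal T_S$, which subdivides the simplex
on $S$. Take two copies $z^+,z^-$ of each vertex $z$ of $\mathcal T$, and
put
\[
 \Sigma=\bigcup_{S\subseteq[n]}\mathcal T_S^+*\mathcal T_{[n]\setminus S}^- .
\]
This complex subdivides the boundary of the $n$-dimensional
crosspolytope, and exchanging the signs is the antipodal map.

\paragraph{The quotient.}
Adjacent vertices of $\Sigma$ with opposite signs have disjoint supports.
By Lemma~\ref{lem:outer}, adjacent vertices with equal signs have
intersecting supports. Hence $z^+$ and $z^-$ are not adjacent and have no
common neighbor. It follows that a simplex of $\Sigma$ is determined by
its unsigned vertices together with the sign of any one of them.
Forgetting the signs therefore identifies exactly the antipodal pairs of
points, and yields a simplicial complex $K$ that triangulates $\RP^d$.
Each vertex of $Q$ is the sum of a vertex of $P$ and a vertex of $P'$, so
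\[
 f_0(K)\leq(k+1)^k\cdot k2^k=\exp\bigl(O(\sqrt d\log d)\bigr).
\]

\paragraph{Counting facets.}
Consider an outer facet $F$ of $Q_S$, of dimension $q=|S|-1$. By
Lemma~\ref{lem:outer}, it is the product of simplices of dimensions
$a_1,\ldots,a_k\geq0$ and a $b$-dimensional join of cubes of dimensions
$b_u\leq k$. By Stirling's formula, the ratio
$\Gamma(\frac{i+1}2)/\sqrt{i!}$ lies between $C^{-i-1}$ and $C^{i+1}$ for
all $i\geq0$. Also, $\prod_ub_u!\leq k^b$. Lemma~\ref{lem:volume} thus
gives
\[
 \sqrt{q!}\,\omega(F)
 \leq C^n\left(\frac{q!}{a_1!\cdots a_k!\,b!}\,k^b\right)^{1/2}
 \leq C^n(2k)^{q/2}.
\]
The last inequality holds because the expression in parentheses is one
term in the multinomial expansion of $(1+\cdots+1+k)^q$, with $k$ ones.

Let $t(S)$ be the number of facets of $\mathcal T_S$, with
$t(\varnothing)=1$. Lemmas~\ref{lem:random} and~\ref{lem:outer} give
$\E\,t(S)\leq C^nk^{|S|/2}$. The variables $t(S)$ and
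$t([n]\setminus S)$ depend on disjoint sets of heights, so they are
independent. Consequently,
\[
 \E f_d(K)=\frac12\sum_{S\subseteq[n]}\E\,t(S)\;\E\,t([n]\setminus S)
 \leq C^nk^{n/2}\leq(Cd)^{d/4}.
\]
Some choice of heights achieves this bound.
\end{proof}

\section{Characteristic classes and cobordism}\label{sec:cobordism}

\subsection{Descent to a Postnikov section}

For a spectrum $X$, we write $\tau_{>n}X$ and $\tau_{\geq n}X$ for its
connective covers, $\tau_{\leq n}X$ for its truncation, and
$\tau_{[a,b]}X$ for the spectrum that keeps the homotopy groups in
degrees $a,\ldots,b$. Let $\ell$ be a prime. We use three known facts.

\begin{enumerate}
\item[(A)] An $E_\infty$-ring spectrum $R$ has a spectrum of units
$gl_1R$, whose infinite loop space is the union $GL_1R$ of the invertible
components of $\Omega^\infty R$. For a connective spectrum $X$, every
$E_\infty$-map $\Sigma^\infty_+\Omega^\infty X\to R$ is adjoint to a map
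of spectra $X\to gl_1R$, and both induce the same map
$\Omega^\infty X\to\Omega^\infty R$. See~\cite{ABGHR}.
\item[(B)] For $n\geq1$ there is an equivalence of spectra
$\tau_{[n,2n-1]}gl_1R\simeq\tau_{[n,2n-1]}R$. See~\cite[Section~5]{MS}.
For $n=1$, both sides are the Eilenberg--MacLane spectrum of $\pi_1R$ in
degree one.
\item[(C)] The mod-two cohomology of every connective cover of $KO$ is
generated over the Steenrod algebra by its bottom class~\cite{Stong}. The
mod-$\ell$ cohomology of $ku=\tau_{\geq0}KU$ is generated over the
Steenrod algebra by classes of degree at most $2\ell-4$~\cite{Adams}.
\end{enumerate}

\begin{lemma}[Doubling lemma]\label{lem:doubling}
Let $X$ be a spectrum with $\pi_iX=0$ for $i\leq0$, and let
$B=\Omega^\infty X$. Suppose that for some $b\geq1$ and all $n\geq0$ the
map $\tau_{>n+b}X\to\tau_{>n}X$ is zero in mod-$\ell$ cohomology. Then,
for $s\geq1$ and $d<2^s$, every class in $H^d(B;\F_\ell)$ is pulled back
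from $P_{bs}B$.
\end{lemma}

\begin{proof}
Let $R=H\F_\ell\wedge\Sigma^\infty_+B$. By (A), the natural
$E_\infty$-map $\Sigma^\infty_+B\to R$ gives a map $X\to gl_1R$ that
induces the Hurewicz map $B\to\Omega^\infty R$. Put
$G=\tau_{\leq2^s-1}\,gl_1R$, and let $u\colon X\to G$ be the resulting
map.

We claim that, for $0\leq i\leq s$, the restriction of $u$ to
$\tau_{>bi}X$ lifts to $\tau_{\geq2^i}G$. For $i=0$ this follows from the
connectivity of $X$. Given a lift for some $i<s$, the obstruction to the
next lift is the composite
\[
 \tau_{>b(i+1)}X\longrightarrow\tau_{>bi}X\longrightarrow
 \tau_{\geq2^i}G\longrightarrow\tau_{[2^i,\,2^{i+1}-1]}G .
\]
Since $R$ is an $H\F_\ell$-module, (B) shows that the target is a finite
product of Eilenberg--MacLane spectra of $\F_\ell$-vector spaces. The
first arrow is zero in mod-$\ell$ cohomology, and hence in cohomology
with coefficients in any such vector space. The obstruction therefore
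vanishes, which proves the claim.

Since $\tau_{\geq2^s}G$ is trivial, $u$ is null on $\tau_{>bs}X$ and so
factors through $\tau_{\leq bs}X$. Applying $\Omega^\infty$, we find that
the composite
\[
 B\longrightarrow\Omega^\infty R\longrightarrow P_{2^s-1}\Omega^\infty R
\]
factors through $P_{bs}B$. A class in $H^d(B;\F_\ell)$ is a map
$\Sigma^\infty_+B\to\Sigma^dH\F_\ell$, and this map extends over $R$. The
class is thus represented by a composite
$B\to\Omega^\infty R\to K(\F_\ell,d)$. For $d<2^s$, the second arrow
factors through $P_{2^s-1}\Omega^\infty R$.
\end{proof}

\begin{lemma}[Stable classical groups]\label{lem:bott}
Let $d\geq1$ and $s=\lceil\log_2(d+1)\rceil$. If $B$ is one of $BO$,
$\mathrm{SO}$, $\mathrm{Sp}$, and $\mathrm U$, then every class in
$H^d(B;\F_2)$ is pulled back from $P_{4s}B$. For every prime $\ell$,
every class in $H^d(BU;\F_\ell)$ is pulled back from $P_{(2\ell-2)s}BU$.
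\end{lemma}

\begin{proof}
By Bott periodicity, each of these spaces is $\Omega^\infty X$, where
$X=\tau_{>0}X'$ and $X'$ is a shift of $KO$ or $KU$. Any four consecutive
degrees contain a nonzero homotopy group of $KO$, and any two contain one
of $KU$. By (C), the mod-two cohomology of $\tau_{>n}X$ is therefore
generated in degrees at most $n+4$. In the complex case, its mod-$\ell$
cohomology is generated in degrees at most $n+2\ell-2$. These generators
vanish on $\tau_{>n+4}X$ and $\tau_{>n+2\ell-2}X$, respectively, for
reasons of degree. Apply Lemma~\ref{lem:doubling} with $b=4$ or
$b=2\ell-2$.
\end{proof}

\subsection{Face bounds from characteristic classes}

\begin{theorem}[Characteristic classes]\label{thm:classes}
Let $K$ be a simplicial complex, and let $d\geq2$. If a nonzero class in
$H^d(K;\F_2)$ is pulled back from $BO$, $\mathrm{SO}$, $\mathrm{Sp}$, or
$\mathrm U$, then $K$ satisfies \eqref{eq:cobordism}. In particular, this
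holds if some product of Stiefel--Whitney classes of a real vector bundle
over $|K|$ is nonzero and has degree $d$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:bott}, the class is pulled back from an $r$-type with
$r=4\lceil\log_2(d+1)\rceil$. Since $m_r\leq Cr^4\leq C\log^4d$,
Corollary~\ref{cor:faces} gives both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cobordism}]
Thom~\cite{Thom} proved that a closed smooth manifold bounds if all its
Stiefel--Whitney numbers vanish. Hence some product of Stiefel--Whitney
classes of $TM$ is nonzero in degree $d$. Pull $TM$ back along a homotopy
equivalence $|K|\to M$, and apply Theorem~\ref{thm:classes}.

For the converse, if $d$ is even, then $\RP^d$ has odd Euler
characteristic and does not bound, and Theorem~\ref{thm:rp} supplies the
triangulation. If $d\geq5$ is odd, take $\RP^{d-5}\times W$, where
$W=\mathrm{SU}(3)/\mathrm{SO}(3)$ is the nonbounding Wu manifold of
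dimension five. This product does not bound, because the unoriented
cobordism ring is a polynomial ring~\cite{Thom}. Fix a triangulation of
$W$. Passing from $\RP^{d-5}$ to the staircase triangulation of the
product multiplies the number of vertices by a constant and the number of
facets by $O(d^5)$.
\end{proof}

\begin{remark}
The smooth structure is used through the tangent bundle and Bott
periodicity. We do not know whether Theorem~\ref{thm:cobordism} extends
to nonsmoothable PL manifolds, or whether the logarithms in
\eqref{eq:cobordism} can be removed.
\end{remark}

\subsection{Geometric applications}

\begin{proof}[Proof of Corollary~\ref{cor:geometric}]
\emph{Aspherical, symplectic, and projective spaces.}
If $M$ is aspherical, then $|K|$ is itself a $1$-type, and
$H^d(K;\F_2)\neq0$. If $M$ is symplectic, the top power of the symplectic
class is nonzero and is pulled back from the $2$-type $K(\R,2)$. For a
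quaternionic projective space, the top power of the generator is pulled
back from $K(\Z,4)$. In each case Corollary~\ref{cor:faces} applies with
$r\leq4$.

\smallskip
\noindent\emph{Classical groups.}
The inclusions of $\mathrm{SO}(n)$ in $\mathrm{SO}$, of $\mathrm U(n)$
and $\mathrm{SU}(n)$ in $\mathrm U$, and of $\mathrm{Sp}(n)$ in
$\mathrm{Sp}$ are surjective on mod-two
cohomology~\cite[Sections~3.D and~4.D]{Hatcher}. Apply
Theorem~\ref{thm:classes} to the top class, whose degree $d$ has order
$n^2$.

\smallskip
\noindent\emph{Pontryagin numbers.}
Up to sign, the Pontryagin classes of $M$ are Chern classes of
$TM\otimes\mathbb C$. A Pontryagin number that is not divisible by $\ell$
therefore gives a nonzero class in $H^d(K;\F_\ell)$ that is pulled back
from $BU$. By Lemma~\ref{lem:bott}, it is pulled back from an $r$-type
with $r\leq C\ell\log d$. Corollary~\ref{cor:faces} then gives
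$\sqrt d\leq C(\ell\log d)^4\log f_0(K)$. This contradicts the hypothesis
on $\ell$ if $c$ is small enough.
\end{proof}

\section*{AI use statement}
The results and the text of this paper were produced by an AI model,
starting from~\cite{FHMNV}.

\end{document}
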